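\documentclass[12pt]{article}
\usepackage[DIV12]{typearea}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cEnd}{\mc{E}nd}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent\emph{Proof: }}
\newcommand{\pfend}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
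\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{Tautological bundles and hyperk\"ahler moduli spaces on manifolds of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $m,n\geq2$ be integers such that $(m-1)(n-1)$ is a square or, equivalently, such that the Beauville--Bogomolov lattices of $K3^{[m]}$-type and of $K3^{[n]}$-type are isometric over $\QQ$. We show that on every hyperk\"ahler manifold of $K3^{[n]}$-type with a generic K\"ahler class, the moduli space of stable projective bundles has a connected component which is a hyperk\"ahler manifold of $K3^{[m]}$-type. Conversely, every manifold of $K3^{[m]}$-type is such a component. The bundles are deformations of extensions of generalised tautological bundles on the Hilbert scheme of $n$ points on a K3 surface.

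\noindent MSC: 14D20, 14J42, 14J60, 53C26
\end{abstract}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
Let $S$ be a projective K3 surface. By work of Mukai, O'Grady, Yoshioka and others, moduli spaces of stable sheaves on $S$ with primitive Mukai vector and generic polarisation are hyperk\"ahler manifolds. One would like to know whether hyperk\"ahler manifolds of higher dimension also have moduli spaces of bundles which are hyperk\"ahler. This question led Wandel \cite{Wan1} to extend Schlickewei's result \cite{Sch} on the stability of tautological bundles on $S^{[2]}$. Stapleton \cite{Sta} proved stability on all Hilbert schemes $S^{[n]}$. Tautological bundles and their generalisations are now known to fill out smooth components of moduli spaces, see \cite{Wan2} and \cite{KRZ}. These components are moduli spaces of sheaves on $S$, or products of such. Moreover the Hilbert schemes have codimension one among the manifolds of $K3^{[n]}$-type, and on a general such manifold there is no surface to start from.

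Beyond Hilbert schemes, Bottini \cite{Bot} has found irreducible components of type OG10 on fourfolds of $K3^{[2]}$-type. On the same fourfolds O'Grady \cite{OG2,OG3} has constructed irreducible components whose normalisation is bimeromorphic to a manifold of $K3^{[k^2+1]}$-type, and isomorphic to one in the polarised and in the very general case. In \cite[Remark 1.4]{OG3} he suggests that manifolds of $K3^{[k^2(n-1)+1]}$-type should arise in a similar way from manifolds of $K3^{[n]}$-type. For arbitrary $n$, Bignami, Buelli, Mac\'ias Tarr\'io, Vacca and Zuliani \cite{BBMVZ} have used Markman's bundles \cite{Mar2} to obtain connected components which are derived equivalent to the base, and in particular have the same dimension.

We will prove O'Grady's suggestion in a stronger and more general form. \emph{Whenever $(m-1)(n-1)$ is a square, every manifold $X$ of $K3^{[n]}$-type with a generic K\"ahler class has a moduli space of stable projective bundles with a connected component $X'$ of $K3^{[m]}$-type, and every manifold of $K3^{[m]}$-type occurs as such an $X'$} (Theorem \ref{main}). The universal bundle induces a Hodge isometry $H^2(X',\QQ)\cong H^2(X,\QQ)$. A comparison of discriminants shows that no other pair $(m,n)$ admits such an isometry. Thus every manifold of $K3^{[n]}$-type, projective or not, has hyperk\"ahler moduli spaces of arbitrarily large dimension, and if $n-1$ is not squarefree it also has some of dimension smaller than its own. For $n=2$ we start from O'Grady's bundles. Here the new points are that the component is smooth, that it meets no other component, and that it is always K\"ahler. We do not determine whether the moduli spaces have further components.

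The construction uses a spherical bundle on $S$ and a rectangular Young diagram with $n-1$ boxes. From these we build a sheaf $K_Z$ on $S$ for every $Z\in S^{[n]}$, which generalises the ideal sheaf of $Z$. Our universal bundle has fibres $\Ext^1(F,K_Z)$, where $F$ runs through a moduli space $M$ of sheaves on $S$ of dimension $2m$. To see that it is locally free we need the semistability of $K_Z$ for all $Z$, however non-reduced. This is the main step. Instead of analysing punctual subschemes we compare two volumes: an unstable $K_Z$ would make the volume of the classifying map smaller than Wirtinger's inequality allows. Afterwards we deform the pair $(S^{[n]},M)$ along twistor lines.

Several ideas are taken from elsewhere. Rectangular diagrams were singled out in related deformation problems by Etingof and Montarani \cite{EM} and by Krug, Reede and Zhang \cite{KRZ}. Our functor is modelled on Addington's $\PP$-functor \cite{Add}, and its extension groups are computed by Krug's method \cite{Kru}. The use of Wirtinger's inequality in hyperk\"ahler geometry is due to Verbitsky \cite{Ver1}. We test stability on $S^n$ as in \cite{Sta}, and we control Chern classes by the rank of an obstruction map as in \cite{Mar1} and \cite{Bec}. The deformation of a bundle on a product follows Markman \cite{Mar2}, as do \cite{OG3} and \cite{BBMVZ}.

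\medskip
\noindent\emph{Notations and Conventions:}
\begin{itemize}
\item We work over $\CC$. A hyperk\"ahler manifold is a compact K\"ahler irreducible holomorphic symplectic manifold, and $q$ is its Beauville--Bogomolov form.
\item For sheaves on a K3 surface, (semi)stable means Gieseker (semi)stable and $\mu$-(semi)stable refers to the slope. In higher dimension stability always refers to the slope.
\item A projective bundle $\mc P$ is the projectivisation of a twisted vector bundle. It is called stable if the latter is, and $\cEnd\,\mc P$ is the endomorphism bundle of the latter.
\item We write $\bar c(\mc E)=c_1(\mc E)/\rk\mc E$. The bounded derived category of $T$ is $D(T)$, and $G^\vee$ is the derived dual.
\end{itemize}

\section{The geometric set-up}\label{setup}
Fix $m,n\geq2$ such that $(m-1)(n-1)$ is a square. Write $n-1=a^2d$ and $m-1=k^2d$ with $d$ squarefree, and put $b=ad$, $l=kd$ and $r=k+l$. Then
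\begin{equation}\label{numbers}
n-1=ab,\qquad m-1=kl,\qquad \frac kr=\frac a{a+b},\qquad 1\leq k\leq l.
\end{equation}

Let $S$ be a K3 surface with $\Pic S=\ZZ H$, where $H$ is ample and $H^2=2r^2-2$. The Mukai vector $v_0=(r,H,r)$ has square $-2$. So there is a unique stable sheaf $E$ with $v(E)=v_0$. It is a $\mu$-stable vector bundle with $\Ext^1(E,E)=0$. We put
\[A=E^\vee,\qquad \pt=(0,0,1),\qquad w=kv_0-\pt=(kr,kH,kr-1).\]
We have $w^2=2kl=2m-2$. The moduli space $M$ of semistable sheaves with Mukai vector $w$ consists of stable sheaves and is a projective hyperk\"ahler manifold of $K3^{[m]}$-type. It carries a universal sheaf $\mc F$, since $kr$ and $kr-1$ are coprime. We refer to \cite{HL} and \cite{Yos} for these facts.

For a smooth variety $T$ and a sheaf $\mc G$ on $T\times S$ we write
\[u(\mc G)=\ch(\mc G)\sqrt{\td_S}=\sum_j u_j(\mc G),\qquad u_j(\mc G)\in H^{2j}(T)\otimes H^*(S),\]
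and we define $\theta_{\mc G}\colon H^*(S)\to H^2(T)$ by $\theta_{\mc G}(x)=-\la x,u_1(\mc G)\ra$, using the Mukai pairing. By Grothendieck--Riemann--Roch, $\theta_{\mc G}(v(G))=c_1(R\pr_{T*}(G^\vee\otimes\mc G))$. The map $\theta_{\mc F}\colon w^\perp\to H^2(M,\ZZ)$ is a Hodge isometry (\cite{OG1}, \cite{Yos}).

A $\mu$-semistable torsion-free sheaf with the same slope as $E$ has Mukai vector $jv_0-t\,\pt$ for some integers $j\geq1$ and $t$. We say that it is \emph{of type $(j,t)$}. It is semistable if and only if $t'/j'\geq t/j$ for all subsheaves of type $(j',t')$.

\begin{lem}\label{general}
\begin{enumerate}[a)]
\item A sheaf of type $(j,t)$ has $t\geq0$, and if $t=0$ it is isomorphic to $E^{\oplus j}$.
\item The sheaves $F\in M$ with $\Hom(F,E)=0$ form a dense open subset $M^\circ$. They are $\mu$-stable and locally free.
\end{enumerate}
\end{lem}
\pf a) A $\mu$-stable sheaf of type $(j,t)$ is simple, so its Mukai vector has square $2j(tr-j)\geq-2$. Hence $t\geq0$, and $t=0$ occurs only for $E$. The general case follows from a filtration with $\mu$-stable factors and $\Ext^1(E,E)=0$.

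b) Let $F\in M$. By stability $\Hom(E,F)=0$, and every subsheaf of type $(j,t)$ has $t\geq1$. If $F$ is not $\mu$-stable, it therefore has a quotient with $t=0$. If it is not locally free, its reflexive hull has $t=0$. In both cases $\Hom(F,E)\neq0$ by a).

It remains to bound the dimension of the locus where $\dim\Hom(F,E)=j>0$. The saturation of the image of the evaluation map $F\to E^{\oplus j}$ is a direct summand, hence all of $E^{\oplus j}$. So $j\leq k$. If $j=k$, then $F$ is the kernel of the natural map $V'\otimes E\to\mc O_x$ for some $x\in S$ and some $k$-dimensional subspace $V'$ of the fibre $A(x)$. These sheaves depend on $kl+2<2m$ parameters.

If $j<k$, the kernel $F'$ has type $(k-j,1)$ and the evaluation is surjective. The sheaf $F'$ is stable and satisfies $\Hom(E,F')=\Hom(F',E)=0$, so $\dim\Ext^1(E,F')=l-k+2j$. Now $F$ is determined by $F'$ and a $j$-dimensional subspace of $\Ext^1(E,F')$. This gives at most
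\[2(k-j)(l+j)+2+j(l-k+j)=2m-j(l-k+j)<2m\]
parameters.\pfend

Next let $W$ be the irreducible unitary representation of $\Sn$ given by the partition $(b+1,b,\dots,b)$ with $a$ parts. Let $\Gamma_i\subset\Sn$ be the stabiliser of $i$ and put $\Gamma_{ij}=\Gamma_i\cap\Gamma_j$. By the branching rule, $W$ contains exactly one irreducible $\Gamma_i$-subrepresentation $W_i$ with the rectangular diagram $(b,\dots,b)$. Let $p_i$ be the orthogonal projection onto $W_i$. We put
\begin{equation}\label{rank}
f=\dim W_i,\qquad N=nfr^{n-1},\qquad \rho=2(m-1)N.
\end{equation}

\begin{lem}\label{rep}
\begin{enumerate}[a)]
\item We have $\dim W=nfk/r$ and $\sum_ip_i=\frac rk\,\mathrm{id}_W$.
\item For $i\neq j$ the space $W_j$ is irreducible under $\Gamma_{ij}$, and $p_i|_{W_j}$ is a non-zero multiple of the transposition $(ij)\colon W_j\to W_i$.
\item The map $\End_{\Gamma_{n-1}}(W)\to\Hom_{\Gamma_{n-1,n}}(W,W_n)$, $\xi\mapsto p_n\xi$, is bijective.
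\end{enumerate}
\end{lem}
\pf a) The hook length formula gives $\dim W=nfa/(a+b)$. The sum of the $p_i$ is a scalar by Schur's lemma, and its trace is $nf$.

b) A rectangle has only one removable box, which gives the irreducibility. The two maps are $\Gamma_{ij}$-equivariant and hence proportional. If $p_ip_j$ vanished for one pair $i\ne j$, it would vanish for all of them. Then $\sum p_i$ would be a projection, contradicting a).

c) For $a=1$ the representation $W$ is trivial and the claim is clear. For $a\geq2$ both spaces have dimension two by the branching rule, and the first is spanned by $\mathrm{id}$ and $p_{n-1}$. If the non-zero maps $p_n$ and $p_np_{n-1}$ were proportional, we would have $W_{n-1}=W_n$. This proper subspace would be invariant under $\Gamma_{n-1}$ and $\Gamma_n$, hence under $\Sn$, which is impossible.\pfend

Finally let $Y=S^{[n]}$. We use the orthogonal decomposition $H^2(Y,\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta$, where $2\delta$ is the class of the exceptional divisor and $q(\delta)=-2ab$. We write $h$ for $H$ regarded as a class on $Y$. The class $\omega_\varepsilon=h-\varepsilon\delta$ is ample for small $\varepsilon>0$.

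Let $I\subset Y\times S^n$ be the isospectral Hilbert scheme, with projections $\pi\colon I\to Y$ and $\nu\colon I\to S^n$. By \cite{Hai} the map $\pi$ is finite and flat of degree $n!$. We denote its fibres by $I_Z\subset S^n$. The functor
\[\Psi=(\pi_*L\nu^*(-))^{\Sn}\colon D_{\Sn}(S^n)\longrightarrow D(Y)\]
is an equivalence (\cite{BKR} and \cite{Hai}, in the form given in \cite{Kru}), and it takes equivariant vector bundles to vector bundles of the same rank. The same holds for its relative version $D_{\Sn}(S^n\times T)\to D(Y\times T)$, which we also call $\Psi$.

\begin{lem}\label{c1}
Let $\mc E$ be an equivariant vector bundle on $S^n$ with $\bar c(\mc E)=\sum_i\pr_i^*\gamma$. Suppose that a transposition acts with trace $\tau\cdot\rk\mc E$ on the fibres over its fixed locus. Then $\bar c(\Psi\mc E)=\gamma-\frac12(1-\tau)\delta$.
\end{lem}
\pf Away from the exceptional divisor $\Psi$ is descent along a free quotient, so only the coefficient of $\delta$ is in question. Near a general point of the fixed locus, $\mc E$ is a sum of copies of $\mc O$ and of $\frac12(1-\tau)\rk\mc E$ copies of $\mc O$ twisted by the sign. On the rational curve in $Y$ over this point, these summands give $\mc O$ and $\mc O(-\delta)$ respectively.\pfend

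\section{Tautological complexes}\label{complexes}
Let $T$ be a smooth projective variety and let $G\in D(S\times T)$. We will only need the cases where $T$ is a point or $T=S$. Put $\mc H_G=R\pr_{T*}(E\otimes G)$. Adjunction gives an evaluation map $A\boxtimes\mc H_G\to G$. Consider the equivariant objects
\[B=A^{\boxtimes n}\otimes W,\qquad C(G)=\bigoplus_{i=1}^n\big(A\boxtimes\dots\boxtimes G\boxtimes\dots\boxtimes A\big)\otimes W_i\]
on $S^n$ and $S^n\times T$, where $G$ stands in the $i$-th place. If $T$ is a point and $G$ is a vector bundle, $\Psi B$ and $\Psi C(G)$ are generalised tautological bundles in the sense of \cite{KRZ}. We define $\Phi(G)$ by the exact triangle
\begin{equation}\label{triangle}
B\boxtimes\mc H_G\longrightarrow C(G)\longrightarrow\Phi(G),
\end{equation}
where the $i$-th component of the first map is the evaluation in the $i$-th place, tensored with $p_i$. All $\Hom$-spaces between equivariant objects are taken in the equivariant category.

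\begin{prop}\label{ext}
Let $G,G'\in D(S\times T)$, $\mc H\in D(T)$ and $c\in\{0,1\}$. Assume that $\Hom^i(\mc H,\mc H_{G'})=0$ for $i<-c$. Then the following holds for all $i\leq2-c$.
\begin{enumerate}[a)]
\item $\Hom^i(B\boxtimes\mc H,\Phi(G'))=0$.
\item If $\mc H=\mc H_G$ and $\Hom^{<0}(G,G')=0$, then
\[\Hom^i(\Phi(G),\Phi(G'))\cong\Hom^i(G,G')\oplus\Hom^{i-2}(G,G').\]
\end{enumerate}
\end{prop}
\pf Write $\mc H'=\mc H_{G'}$, $L^*=\Hom^*(\mc H,\mc H')$ and
\[R_j=\Ext^*(A,A)^{\otimes j}=\CC[t_1,\dots,t_j]/(t_1^2,\dots,t_j^2),\qquad\deg t_i=2.\]

a) By the K\"unneth formula and Frobenius reciprocity, the map from $\Hom^*(B\boxtimes\mc H,B\boxtimes\mc H')$ to $\Hom^*(B\boxtimes\mc H,C(G'))$ takes the form
\[\Hom_{\Sn}(W,W\otimes R_n)\otimes L^*\longrightarrow\Hom_{\Gamma_n}(W,W_n\otimes R_{n-1})\otimes L^*.\]
It sends $(\xi'+\xi''t_n)\otimes y$ to $p_n\xi'\otimes y+p_n\xi''\otimes t_ny$, where $\xi',\xi''$ do not involve $t_n$, and $t_n$ acts on $L^*$ through $\mc H'$. In total degrees $\leq3-c$ only the parts of $R_n$ and $R_{n-1}$ of degree $0$ and $2$ contribute. The map is triangular with respect to the degree in $L^*$, and its diagonal part is induced by $\xi\mapsto p_n\xi|_{t_n=0}$. In degree $0$ this sends $\mathrm{id}_W$ to $p_n$ and is bijective. In degree $2$ an element of either side is determined by its coefficient of $t_{n-1}$, and we obtain the bijection of Lemma \ref{rep} c). So the map is bijective in total degrees $\leq3-c$, which proves a).

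b) By a) we have $\Hom^i(\Phi(G),\Phi(G'))\cong\Hom^i(C(G),\Phi(G'))$ for $i\leq2-c$. Serre duality on $S$ gives $\Hom^*(G,A\boxtimes\mc H')=L^*[-2]$. The object $C(G)$ is induced from its $n$-th summand, and $\Gamma_n$ has two orbits on the summands of $C(G')$. Therefore
\begin{align*}
\Hom^*(C(G),B\boxtimes\mc H')&=\Hom_{\Gamma_n}(W_n,W\otimes R_{n-1})\otimes L^*[-2],\\
\Hom^*(C(G),C(G'))&=\Hom_{\Gamma_n}(W_n,W_n\otimes R_{n-1})\otimes\Hom^*(G,G')\\
&\qquad\oplus\Hom_{\Gamma_{n-1,n}}(W_n,W_{n-1}\otimes R_{n-2})\otimes L^*[-2].
\end{align*}
In total degrees $\leq3-c$, only the degree $0$ parts of $R_{n-1}$ and $R_{n-2}$ contribute to the two terms containing $L^*[-2]$. In this range both terms are thus equal to $L^*[-2]$. The map between them is the identity tensored with $p_{n-1}|_{W_n}$, so it is bijective by Lemma \ref{rep} b). Hence in degrees $\leq2-c$ the space $\Hom^*(C(G),\Phi(G'))$ is isomorphic to the remaining term. Finally $\Hom_{\Gamma_n}(W_n,W_n\otimes R_{n-1})$ is $\CC$ in degree $0$ and $\End_{\Gamma_{n-1,n}}(W_n)=\CC$ in degree $2$.\pfend

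\begin{lem}\label{slopes}
For a vector bundle $G$ on $S$ we have
\[\bar c(\Psi C(G))-\bar c(\Psi B)=\frac1n\Big(\bar c(G)+\frac hr-\frac\delta{ar}\Big).\]
\end{lem}
\pf We apply Lemma \ref{c1}. The class $\gamma$ is $-H/r$ for $B$ and $\frac1n(\bar c(G)-(n-1)H/r)$ for $C(G)$. On an irreducible representation the sum of all transpositions acts as the sum of the contents of the boxes. This sum is $ab(b-a)/2$ for the rectangle and $ab(b-a)/2+b$ for $W$. The interchange of the two factors of $A(x)\otimes A(x)$ has trace $r$, and a transposition preserves $n-2$ of the summands of $C(G)$. With $ab=n-1$ we obtain
\[\tau(B)=\frac{b-a+2/a}{nr},\qquad\tau(C(G))=\frac{b-a}{nr}.\]
The second formula also holds for $n=2$, where both sides vanish.\pfend

Now take $T=S$ and $G=\mc O_\Delta$, so that $\mc H_G=E$. Applying $\Psi$ to the first map in (\ref{triangle}) gives a homomorphism
\[\ev\colon V\boxtimes E\longrightarrow Q\]
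on $Y\times S$. Here $V=\Psi B$ is a vector bundle of rank $r^n\dim W=Nk$. Since $C(\mc O_\Delta)$ is flat over $S^n$, the object $Q$ is a sheaf which is flat over $Y$. The fibres over $Z\in Y$ are
\begin{equation}\label{fibres}
V_Z=H^0(I_Z,B)^{\Sn},\qquad Q_Z=H^0\big(I_Z,(A^{\boxtimes(n-1)}\boxtimes\mc O_S)\otimes W_n\big)^{\Gamma_n}.
\end{equation}
The second space is an $\mc O_S$-module of length $N$ via the last projection. Let $K$ be the kernel of $\ev$.

\begin{prop}\label{surj}
The map $\ev$ is surjective. Hence $\Psi\Phi(\mc O_\Delta)=K[1]$, and $K$ is a flat family of torsion-free sheaves $K_Z\subset V_Z\otimes E$ with Mukai vector $Nw$.
\end{prop}
\pf Let $U\subset S$ be an affine open set containing $Z$ and put $J=H^0(U,A)$,
\[J_+=(J^{\otimes n}\otimes W)^{\Sn},\qquad J_0=(J^{\otimes(n-1)}\otimes W_n)^{\Gamma_n}.\]
As $I_Z$ is closed in $U^n$, the space $V_Z$ is a quotient of $J_+$ and $Q_Z$ is a quotient of $J_0\otimes\mc O_U$. The projection $p_n$ defines a map $J_+\to J_0\otimes J$. It is injective, because an invariant tensor killed by $p_n$ is killed by $\sum p_i$. A non-zero vector $e\in E(x)$ with $x\in U$ defines a non-zero linear form on $J$. By Nakayama's lemma it suffices to show that contraction with $e$ maps $J_+$ onto $J_0$.

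For this we may replace $J$ by its sufficiently large finite-dimensional subspaces. Then $J_+$ and $J_0$ are the irreducible $GL(J)$-modules with highest weights $(b+1,b,\dots,b)$ and $(b,\dots,b)$, and $J_+$ is the Cartan component of $J_0\otimes J$. By the Borel--Weil theorem, the transpose $J_0^*\otimes J^*\to J_+^*$ is the multiplication of sections of two line bundles on a flag variety. Multiplication by the non-zero section $e$ is injective, so the contraction is surjective.\pfend

\begin{prop}\label{donaldson}
For $x=(x_0,x_1,x_2)\in w^\perp$ we have
\begin{equation}\label{theta}
\theta_K(x)=fr^{n-1}\Big(x_1-\frac{x_0}rh+\frac{x_0}{ar}\delta\Big).
\end{equation}
Consequently there is a Hodge isometry $\psi\colon H^2(M,\QQ)\to H^2(Y,\QQ)$ with $\theta_K=fr^{n-1}\,\psi\circ\theta_{\mc F}$ on $w^\perp$.
\end{prop}
\pf The condition $\la x,w\ra=0$ says that $\la x,v_0\ra=-x_0/k$. So $\theta_{V\boxtimes E}(x)=x_0N\bar c(\Psi B)$. The sheaf $Q$ is supported on the universal subscheme, which has codimension two, and it has generic rank $fr^{n-1}$ there. Its direct image on $Y$ is $\Psi C(\mc O_S)$. Hence
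\[\theta_Q(x)=x_0N\bar c(\Psi C(\mc O_S))-fr^{n-1}x_1,\]
and (\ref{theta}) follows from Lemma \ref{slopes}.

Multiplication by $\exp(-H/r)$ preserves the Mukai pairing. It takes $w$ to $(kr,0,-l/r)$. So it takes $x$ to $(x_0,\gamma,x_0l/(kr^2))$, where $\gamma=x_1-x_0H/r$. Since $l/k=b/a$, we get
\[x^2=\gamma^2-\frac{2bx_0^2}{ar^2}=q\Big(\gamma+\frac{x_0}{ar}\delta\Big).\]
This proves the last assertion.\pfend

\section{Destabilising subsheaves of the sheaves $K_Z$}\label{semistability}
The sheaf $K_Z$ has type $(Nk,N)$. Since $E$ is $\mu$-stable, its saturated subsheaves of the same slope are the sheaves $K_Z\cap(V'\otimes E)$ for subspaces $V'\subset V_Z$. Such a subsheaf has type $(\dim V',\dim Q')$, where $Q'=\ev(V'\otimes E)$. So $K_Z$ is stable if and only if
\begin{equation}\label{crit}
k\dim Q'>\dim V'\qquad\text{for all }0\neq V'\subsetneq V_Z.
\end{equation}

\begin{lem}\label{reduced}
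If $Z$ is reduced, then $K_Z$ is stable.
\end{lem}
\pf Let $A_1,\dots,A_n$ be the fibres of $A$ at the points of $Z$, equipped with hermitian metrics. Then
\[V_Z=A_1\otimes\dots\otimes A_n\otimes W,\qquad Q_Z=\bigoplus_iQ_i,\qquad Q_i=\bigotimes_{j\neq i}A_j\otimes W_i.\]
We let the $p_i$ and the permutations act on $V_Z$ through the factor $W$ only. We have $Q'=\bigoplus Q_i'$, where $Q_i'\subset Q_i$ is the smallest subspace with $p_iV'\subset A_i\otimes Q'_i$. Let $p'$ be the orthogonal projection onto $V'$. The operator $p_ip'p_i$ has image $p_iV'$ and eigenvalues in $[0,1]$. Hence
\[r\dim Q_i'\geq\dim p_iV'\geq\tr(p_ip').\]
Summing over $i$ and using Lemma \ref{rep} a), we find $k\dim Q'\geq\dim V'$.

Suppose that equality holds. Then $V'_i=p_iV'$ is equal to $A_i\otimes Q_i'$, so it is invariant under $\End(A_i)$. Moreover $p_ip'p_i$ is the identity on $V'_i$, so $V_i'\subset V'$. It follows that $p_iV'_j\subset V'_i$, and Lemma \ref{rep} b) yields $(ij)V'_j=V'_i$. Thus $V'_n$ is invariant under all the algebras $\End(A_j)$. It is also invariant under $(ni)(ij)(jn)=(ij)$ for distinct $i,j<n$, hence under $\Gamma_n$. As $W_n$ is irreducible, $V'_n$ is either $0$ or $p_nV_Z$. Accordingly $V'=\sum V_i'$ is $0$ or $V_Z$. This proves (\ref{crit}).\pfend

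Let $M_N$ be the moduli space of semistable sheaves with Mukai vector $Nw$, and let $Y^\circ\subset Y$ be the dense open set where $K_Z$ is stable. We have a classifying morphism $g\colon Y^\circ\to M_N$ with image in the smooth locus. We will use three known results about $M_N$. They apply because $\Pic S=\ZZ H$, so that $H$ is generic.

\begin{enumerate}[(I)]
\item (Perego--Rapagnetta, \cite{PR1} and \cite[Thm.\ 1.6, Prop.\ 3.5]{PR2}.) The space $M_N$ is a projective irreducible symplectic variety. In particular it has canonical singularities and trivial canonical class, and the holomorphic two-forms on its smooth locus are the multiples of a symplectic form. The group $H^2(M_N,\ZZ)$ carries a pure Hodge structure and a quadratic form satisfying the Fujiki relation, and it injects into the cohomology of the stable locus. Mukai's map on the stable locus extends to a Hodge isometry $\lambda\colon w^\perp\to H^2(M_N,\ZZ)$. So $g^*\lambda(x)=\theta_K(x)|_{Y^\circ}$.

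\item (\cite[Thm.\ 7.5]{EGZ} and \cite[Thm.\ A]{GGK}.) Every ample class on $M_N$ contains a positive current with bounded local potentials which is a Ricci-flat K\"ahler metric on the smooth locus. All holomorphic forms on the smooth locus are parallel for this metric.

\item (\'Alvarez-C\'onsul--King \cite{AK}, King \cite{Kin}.) Let $s'\gg s\gg0$ be multiples of $3$ and let $\chi$ be the Hilbert polynomial belonging to $Nw$. In a given bounded family, a torsion-free sheaf $G$ with Mukai vector $Nw$ is semistable if and only if the Kronecker module
\[H^0(G(sH))\otimes H^0(\mc O_S((s'-s)H))\longrightarrow H^0(G(s'H))\]
is semistable. This means that some semi-invariant with values in a positive power of
\[\det H^0(G(s'H))^{\chi(s)}\otimes\det H^0(G(sH))^{-\chi(s')}\]
does not vanish on it. The semi-invariants belonging to a sufficiently divisible power embed $M_N$ into a projective space. The same holds for $M$.
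\end{enumerate}
The line bundle in (III) corresponds to the vector
\begin{equation}\label{xvector}
x=\chi(s)\,v(\mc O_S(-s'H))-\chi(s')\,v(\mc O_S(-sH))\in w^\perp.
\end{equation}
Thus $\lambda(x)$ and $\theta_{\mc F}(x)$ are ample.

\begin{lem}\label{ample}
For $s'\gg s\gg0$ the class $\theta_K(x)$ is ample on $Y$. For all sufficiently small $\varepsilon>0$ the class $\psi^{-1}(\omega_\varepsilon)$ is ample on $M$.
\end{lem}
\pf We have $x_0=\chi(s)-\chi(s')<0$, and $x_1/|x_0|$ tends to $sH$ for $s'\to\infty$. By (\ref{theta}) the class $\theta_K(x)$ is a positive multiple of $\omega_\varepsilon$, where $\varepsilon$ tends to $1/(a(rs+1))$. This gives the first claim. It also shows that $\psi^{-1}(\omega_\varepsilon)$ is ample for a sequence of positive $\varepsilon$ tending to zero. The second claim follows by convexity.\pfend

\begin{thm}\label{semistable}
The sheaf $K_Z$ is semistable for every $Z\in Y$.
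\end{thm}
\pf Let $x$ be as in (\ref{xvector}) and consider the ample classes $L=\theta_K(x)$ and $\ell=\lambda(x)$. By (III) the semi-invariants give a linear system in a multiple of $L$ which defines $g$. Its base locus is the set of all $Z$ for which $K_Z$ is not semistable. Let $\beta\colon\widetilde Y\to Y$ be the blow-up of the base ideal and $\tilde g\colon\widetilde Y\to M_N$ the induced morphism. Then $\beta^*L=\tilde g^*\ell+D$ with an effective $\QQ$-Cartier divisor $D$, and
\[L^{2n}-(\tilde g^*\ell)^{2n}=\sum_{i=0}^{2n-1}D\cdot(\beta^*L)^i\cdot(\tilde g^*\ell)^{2n-1-i}.\]
The classes $\beta^*L$ and $\tilde g^*\ell$ are nef, and their sum is ample because $\widetilde Y\subset Y\times M_N$. If the base locus is not empty, then $D\neq0$ and the right-hand side is positive. So it suffices to prove
\begin{equation}\label{volume}
(\tilde g^*\ell)^{2n}\geq L^{2n}.
\end{equation}

Let $\omega$ be the current in the class $\ell$ given by (II), and let $\sigma_S$ be a symplectic form on $S$. On a resolution of $M_N$ the class $\lambda(\sigma_S)$ is represented by a holomorphic two-form $\sigma$. On the smooth locus of $M_N$ it is symplectic and parallel. Comparing it with the metric we obtain a parallel antilinear operator on the tangent bundle whose square is hermitian and negative definite. If this square had more than one eigenvalue, its eigenspaces would split $\sigma$ into linearly independent parallel, hence holomorphic, two-forms. This is excluded by (I). So after rescaling $\sigma_S$, every tangent space has linear coordinates in which
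\[\omega=\frac i2\sum dz_j\wedge d\bar z_j,\qquad\sigma=\sum dz_{2j-1}\wedge dz_{2j}.\]
On a complex subspace of dimension $2e$ there are unitary coordinates in which $\sigma$ restricts to $\sum_{j\leq e}c_j\,dz_{2j-1}\wedge dz_{2j}$ with $0\leq c_j\leq1$. On such a subspace we therefore have Wirtinger's inequality
\begin{equation}\label{wirtinger}
\frac{\omega^{2e}}{(2e)!}\geq\frac{(\sigma\bar\sigma)^e}{4^e\,e!^2},
\end{equation}
with equality on the whole tangent space.

On a variety of dimension $2e$ with a Fujiki relation, a real class $\alpha$ and a non-zero class $\sigma$ of type $(2,0)$ satisfy
\begin{equation}\label{fujiki}
\int\frac{\alpha^{2e}}{(2e)!}=\Big(\frac{2q(\alpha)}{q(\sigma,\bar\sigma)}\Big)^e\int\frac{(\sigma\bar\sigma)^e}{4^e\,e!^2}.
\end{equation}
Recall also from Bedford--Taylor theory that the top power of a closed positive $(1,1)$-current with bounded potentials has the total mass predicted by its cohomology class, and puts no mass on proper analytic subsets. We apply this to the pullbacks of $\omega$ to resolutions of $M_N$ and of $\widetilde Y$.

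First we integrate the equality case of (\ref{wirtinger}) over $M_N$. By (\ref{fujiki}) and (I) this gives $2x^2=\la\sigma_S,\bar\sigma_S\ra$. Let $\sigma_Y$ be the holomorphic two-form on $Y$ with class $\theta_K(\sigma_S)$. By Proposition \ref{donaldson} the map $\theta_K$ is a multiple of an isometry, so $2q(L)=q(\sigma_Y,\bar\sigma_Y)$.

Next, $g^*\sigma$ extends holomorphically to $Y$, since it is the pullback of a holomorphic form under a rational map of smooth projective varieties. By (I) the class of $g^*\sigma-\sigma_Y$ vanishes on $Y^\circ$, so it is a linear combination of divisor classes. As it has type $(2,0)$, we get $g^*\sigma=\sigma_Y$. We now apply (\ref{wirtinger}) with $e=n$ to the image of $dg$. Where $dg$ is not injective, both sides pull back to zero. Together with (\ref{fujiki}) on $Y$ this yields
\[\frac{(\tilde g^*\ell)^{2n}}{(2n)!}=\int_{Y^\circ}\frac{g^*\omega^{2n}}{(2n)!}\geq\int_Y\frac{(\sigma_Y\bar\sigma_Y)^n}{4^n\,n!^2}=\frac{L^{2n}}{(2n)!},\]
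which is (\ref{volume}).\pfend

\begin{cor}\label{vanishing}
For all $Z\in Y$ and $F\in M$ we have $\Hom(F,K_Z)=\Hom(K_Z,F)=0$.
\end{cor}
\pf Otherwise $F$ is a Jordan--H\"older factor of the semistable sheaf $K_Z$. A Jordan--H\"older filtration has the form $K_Z\cap(V_i\otimes E)$ for a flag of subspaces $V_i\subset V_Z$. So $F$ has colength one in $V'\otimes E$, where $V'=V_i/V_{i-1}$ has dimension $k$. The quotient $V'\otimes E\to\mc O_x$ is supported at a point of $Z$, and it defines a map $V'\to A(x)$ which is injective because $\Hom(E,F)=0$. Since $V'\otimes E$ is the reflexive hull of $F$ and $E$ is simple, the subspace $V'\subset A(x)$ depends only on the isomorphism class of $F$.

Let $U$ be an open neighbourhood of $Z$ on which $E$ is trivial and let $\phi$ be an automorphism of $E|_U$. Applying $1\otimes\phi$ over $U$, and changing nothing outside $Z$, we turn $K_Z$ into a new subsheaf $\phi K_Z\subset V_Z\otimes E$. The same operation applies to the steps and to the factors of the filtration. By (\ref{fibres}) the data $(V_Z,Q_Z,\ev)$ depend functorially on $E|_U$. So $\phi$ induces an automorphism $\phi_V$ of $V_Z$ such that $\phi_V\otimes\phi$ preserves $K_Z|_U$. Hence
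\[\phi K_Z=(\phi_V^{-1}\otimes1)K_Z\cong K_Z.\]
The factors of the transformed filtration have the same reduced Hilbert polynomial as $K_Z$, so they are semistable. Thus $\phi F$ lies in $M$ and is again a Jordan--H\"older factor of $K_Z$. But $0<k<r$, so as $\phi$ varies the subspace $V'\subset A(x)$ runs through an infinite Grassmannian. This gives infinitely many non-isomorphic Jordan--H\"older factors, a contradiction.\pfend

\section{The universal bundle}\label{universal}
Let $\mc U$ be the first relative extension sheaf of $\mc F$ by $K$ along $Y\times M\times S\to Y\times M$. By Corollary \ref{vanishing} and Serre duality, $\Ext^i(F,K_Z)=0$ for $i\neq1$. So $\mc U$ is a vector bundle of rank $Nw^2=\rho$ with fibres $\Ext^1(F,K_Z)$. By Proposition \ref{surj} its restriction to $Y\times\{F\}$ is
\[\mc U_F\cong\Psi\Phi(F^\vee).\]

\begin{prop}\label{local}
The projective bundles $\PP(\mc U_F)$ for $F\in M$ are pairwise non-isomorphic. They satisfy $h^0(\cEnd\,\mc U_F)=1$ and $h^1(\cEnd\,\mc U_F)=2m$.
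\end{prop}
\pf The complex $\mc H_{F^\vee}=R\Hom(F,E)$ lies in degrees $0$ and $1$, because $\Hom(E,F)=0$. Proposition \ref{ext} b) with $c=1$ gives $\Ext^i(\mc U_F,\mc U_{F'})\cong\Ext^i(F',F)$ for $i=0,1$. If the projectivisations of $\mc U_F$ and $\mc U_{F'}$ are isomorphic, the two bundles differ by a line bundle. It is trivial since their first Chern classes agree, and then $F\cong F'$.\pfend

\begin{prop}\label{stable}
Let $\varepsilon>0$ be sufficiently small. Then $\mc U$ is stable with respect to $\omega_\varepsilon+t\,\psi^{-1}(\omega_\varepsilon)$ for all sufficiently large $t$.
\end{prop}
\pf For a subsheaf $\mc S\subset\mc U_F$ with $0<\rk\mc S<\rho$ put $\xi(\mc S)=\bar c(\mc S)-\bar c(\mc U_F)$. We first show that for small $\varepsilon$ the numbers $q(\omega_\varepsilon,\xi(\mc S))$ are bounded above by a negative constant which is independent of $F\in M^\circ$ and $\mc S$. We may assume that $\mc S$ is saturated.

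For $F\in M^\circ$ the complex $\mc H_{F^\vee}$ is a vector space of dimension $\la w,v_0\ra=l-k$ in degree one. So (\ref{triangle}) becomes an exact sequence of vector bundles
\[0\longrightarrow C(F^\vee)\longrightarrow\Phi(F^\vee)\longrightarrow B^{\oplus(l-k)}\longrightarrow0.\]
The bundles $A$ and $F^\vee$ are $\mu$-stable, of equal slope and not isomorphic. Hence $B$ and $C(F^\vee)$ are polystable of equal slope for $\sum\pr_i^*H$, and they have no invariant subsheaves of this slope and of smaller positive rank (see \cite[Sect.\ 2]{KRZ}).

Over the locus of $n$ distinct points, $\mc S$ pulls back to an invariant subsheaf of $\Phi(F^\vee)$. Let $\mc S'$ be its saturated extension to $S^n$. As the big diagonal has codimension two, $q(h,\xi(\mc S))$ is a positive multiple of $\mu(\mc S')-\mu(\Phi(F^\vee))$. So $q(h,\xi(\mc S))\leq0$, and there are two cases.

a) $q(h,\xi(\mc S))<0$. Then $q(h,\xi(\mc S))\leq-1/\rho^2$. Fix an ample class $\omega_{\varepsilon_1}$. The $\mc U_F$ form a bounded family, so $q(\omega_{\varepsilon_1},\xi(\mc S))$ is uniformly bounded above. For small $\varepsilon$ the claim follows from $\omega_\varepsilon=(1-\varepsilon/\varepsilon_1)h+(\varepsilon/\varepsilon_1)\omega_{\varepsilon_1}$.

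b) $q(h,\xi(\mc S))=0$. Then $\mc S'\cap C(F^\vee)$ is $0$ or $C(F^\vee)$. In the first case $\mc S'$ agrees in codimension one with a non-zero equivariant direct summand of $B^{\oplus(l-k)}$. As it is reflexive, it is isomorphic to this summand. This contradicts the vanishing of $\Hom(B,\Phi(F^\vee))$ given by Proposition \ref{ext} a). So $\mc S'$ is an extension of $B^{\oplus j}$ by $C(F^\vee)$ with $0\leq j<l-k$, and $\mc S=\Psi\mc S'$. By Lemma \ref{slopes},
\[\bar c(\Psi C(F^\vee))=\bar c(\Psi B)-\frac{\delta}{anr}.\]
Hence $\xi(\mc S)$ is one of finitely many negative multiples of $\delta$. Since $q(\omega_\varepsilon,\delta)>0$, the claim follows in this case too.

Now let $\mc S\subset\mc U$ be a subsheaf with $0<\rk\mc S<\rho$, and write $\bar c(\mc S)-\bar c(\mc U)=\xi_Y+\xi_M$ according to the two factors. Restricting to a general $F\in M^\circ$, we see that $q(\omega_\varepsilon,\xi_Y)$ is bounded above by a negative constant. Restricting to a general $Z\in Y$, we see that $q(\psi^{-1}\omega_\varepsilon,\xi_M)$ is bounded above. By the Fujiki relations, the degree of $\xi_Y+\xi_M$ is
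\[c'\,t^{2m}\,q(\omega_\varepsilon,\xi_Y)+c''\,t^{2m-1}\,q(\psi^{-1}\omega_\varepsilon,\xi_M)\]
with positive constants $c',c''$. For large $t$ this is negative for all $\mc S$.\pfend

It remains to control the second Chern class. Let $T$ be a hyperk\"ahler manifold. The Lie algebra $\mathfrak{so}(H^2(T))$ acts on $H^*(T)$ as the semisimple part of the degree zero piece of the Looijenga--Lunts--Verbitsky algebra (\cite{LL}, \cite{Ver3}). We call a class \emph{invariant} if this action kills it. The action depends only on the cohomology ring, and it contains the $\mathfrak{su}(2)$ of every hyperk\"ahler metric.

Contraction with $\eta\in H^1(T,\mc T_T)$ is, up to a scalar, the commutator of the multiplication by $\eta\lrcorner\,\sigma_T$ with the contraction by $\sigma_T^{-1}$. So it belongs to $\mathfrak{so}(H^2(T,\CC))$. These contractions form the part of Hodge type $(-1,1)$, and together with their conjugates they generate the whole algebra. A rational class which is killed by all of them is therefore invariant.

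For a sheaf $\mc G$ on $T\times S$ such that $u_0(\mc G)$ is a non-zero multiple of $w$, we put
\[\tilde u(\mc G)=u(\mc G)\cdot\exp\big(-\la w,u_1(\mc G)\ra/\la w,u_0(\mc G)\ra\big).\]
Then $\la w,\tilde u_1\ra=0$, and $\la x,\tilde u_1\ra=-\theta_{\mc G}(x)$ for $x\in w^\perp$.

\begin{lem}\label{invariant}
Assume in addition that $T$ is projective, that $\theta_{\mc G}$ is injective on $w^\perp$ and that $\dim\Ext^2(\mc G,\mc G)\leq23$. Then $\la w,\tilde u(\mc G)\ra$ is invariant.
\end{lem}
\pf Write $u=u(\mc G)$ and $HT^2=H^2(\mc O)\oplus H^1(\mc T)\oplus H^0(\bigwedge^2\mc T)$. The exponential Atiyah class defines a linear map $HT^2(T\times S)\to\Ext^2(\mc G,\mc G)$. By \cite[Thm.\ B]{Hua}, the image of its kernel under the Duflo automorphism annihilates the Mukai vector $u\sqrt{\td_T}$ of $\mc G$. The class $\sqrt{\td_T}$ is invertible, and $H^1(\mc T_T)$ acts by derivations which kill it. It follows that the map
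\[H^1(\mc T_T)\oplus H^2(\mc O_T)\oplus HT^2(S)\longrightarrow H^*(T\times S),\qquad\zeta\longmapsto\zeta\lrcorner\,u,\]
has rank at most $23$.

We claim that it is injective on the $23$-dimensional subspace $H^2(\mc O_T)\oplus HT^2(S)$. Recall that $HT^2(S)$ acts on $H^*(S)$ by operators which are skew for the Mukai pairing, and that $\xi\mapsto\xi\lrcorner\,\sigma_S$ is injective. Suppose that $\alpha u+\xi\lrcorner\,u=0$ with $\alpha\in H^2(\mc O_T)$ and $\xi\in HT^2(S)$. The component of degree zero on $T$ gives $\xi\lrcorner\,w=0$, and so $\xi\lrcorner\,\sigma_S\in w^\perp$. Pairing the component of degree two with $\sigma_S$ gives $\theta_{\mc G}(\xi\lrcorner\,\sigma_S)=0$. Thus $\xi=0$, and then $\alpha=0$.

Hence for every $\eta\in H^1(\mc T_T)$ there are $\alpha$ and $\xi$ with $\eta\lrcorner\,u=\alpha u+\xi\lrcorner\,u$. Again the component of degree zero gives $\xi\lrcorner\,w=0$. Pairing with $w$ we find
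\[\eta\lrcorner\,\la w,u\ra=\alpha\la w,u\ra.\]
In particular $\eta\lrcorner\,\la w,u_1\ra=\alpha\la w,u_0\ra$. As $\eta$ acts by a derivation, it kills $\la w,\tilde u\ra$.\pfend

Using $q$, we regard $\psi$ as an element of $H^2(Y)\otimes H^2(M)$.

\begin{prop}\label{discriminant}
We have $c_2(\cEnd\,\mc U)=\Delta_Y+\kappa\psi+\Delta_M$, where $\Delta_Y\in H^4(Y,\QQ)$ and $\Delta_M\in H^4(M,\QQ)$ are invariant and $\kappa$ is a non-zero rational number.
\end{prop}
\pf We check that Lemma \ref{invariant} applies to $K$ and to $\mc F$. The maps $\theta_K$ and $\theta_{\mc F}$ are injective on $w^\perp$. Proposition \ref{ext} b) with $T=S$, $G=G'=\mc O_\Delta$ and $c=0$ gives
\[\dim\Ext^2(K,K)=\dim HH^2(S)+\dim HH^0(S)=22+1.\]
The relative self-extension sheaves of $\mc F$ over $M$ are $\mc O_M$, $\mc T_M$ and $\mc O_M$. Hence
\[\dim\Ext^2(\mc F,\mc F)\leq h^2(\mc O_M)+h^1(\mc T_M)+h^0(\mc O_M)=1+21+1.\]

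By Grothendieck--Riemann--Roch, $\ch(\mc U)=\sum_{i,j}(-1)^i\la u_i(\mc F),u_j(K)\ra$. Replacing $u$ by $\tilde u$ multiplies this by the exponential of a class in $H^2$. This does not change $\ch(\cEnd\,\mc U)$, and it makes the component in $H^2$ vanish. Therefore
\[-\frac1{2\rho}\,c_2(\cEnd\,\mc U)=\la w,\tilde u_2(K)\ra-\la\tilde u_1(\mc F),\tilde u_1(K)\ra+N\la w,\tilde u_2(\mc F)\ra.\]
The outer terms are invariant. If $x_i$ and $x_i^*$ are dual bases of $w^\perp\otimes\QQ$, then
\[\la\tilde u_1(\mc F),\tilde u_1(K)\ra=\sum_i\theta_K(x_i)\otimes\theta_{\mc F}(x_i^*)=fr^{n-1}\psi\]
by Proposition \ref{donaldson}.\pfend

\section{Deformation along twistor lines}\label{twistor}
Put $\Lambda=H^2(Y,\ZZ)$ and $\Lambda'=H^2(M,\ZZ)$. Let $\mathfrak M$ and $\mathfrak M'$ be the connected components of the moduli spaces of marked hyperk\"ahler manifolds which contain $Y$ and $M$. Every manifold of $K3^{[n]}$-type or of $K3^{[m]}$-type has a marking which places it in $\mathfrak M$ or $\mathfrak M'$ respectively. We use $\psi$ to identify the two period domains with the space of oriented positive planes in $\Lambda_\RR$.

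\begin{defi}
Let $X\in\mathfrak M$ and $X'\in\mathfrak M'$ have the same period. Let $\omega$ be a K\"ahler class on $X$ such that $\psi^{-1}\omega$ is a K\"ahler class on $X'$, and let $\mc P$ be a $\PP^{\rho-1}$-bundle on $X\times X'$. We call $(X,X',\omega,\mc P)$ \emph{admissible} if the following conditions hold.
\begin{enumerate}[a)]
\item $c_2(\cEnd\,\mc P)=\Delta_X+\kappa\psi+\Delta_{X'}$ with invariant classes $\Delta_X$ and $\Delta_{X'}$.
\item $\mc P$ is stable with respect to $\omega+t\,\psi^{-1}\omega$ for some $t>0$.
\item The bundles $\mc P_z=\mc P|_{X\times\{z\}}$ for $z\in X'$ are pairwise non-isomorphic, with $h^0(\cEnd\,\mc P_z)=1$ and $h^1(\cEnd\,\mc P_z)=2m$.
\end{enumerate}
\end{defi}

By Lemma \ref{ample} and Propositions \ref{local}, \ref{stable} and \ref{discriminant}, the quadruple $(Y,M,\omega_\varepsilon,\PP(\mc U))$ is admissible for small $\varepsilon>0$.

For an admissible quadruple, the twistor families of $(X,\omega)$ and $(X',\psi^{-1}\omega)$ have the same periods. These are the oriented planes $\Pi$ in the three-space spanned by $\omega$ and the period of $X$. We denote the fibres by $(X_\Pi,\omega_\Pi)$ and $X'_\Pi$.

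\begin{lem}\label{step}
Let $(X,X',\omega,\mc P)$ be admissible. Then all $\mc P_z$ are $\omega$-stable. For every $\Pi$ as above there is a holomorphic structure $\mc P_\Pi$ on the differentiable bundle underlying $\mc P$ such that $(X_\Pi,X'_\Pi,\omega_\Pi,\mc P_\Pi)$ is admissible.
\end{lem}
\pf Give $X$ and $X'$ the Ricci-flat metrics in the classes $\omega$ and $t\psi^{-1}\omega$. Choose the quaternionic structures so that $t\psi^{-1}$ matches the two triples of K\"ahler classes. On $H^2$ the group $SU(2)$ rotates this triple and fixes its orthogonal complement, so $\psi$ is equivariant. By condition a) the class $c_2(\cEnd\,\mc P)$ is then $SU(2)$-invariant for the product structure.

By condition b) the bundle $\mc P$ has a unique Hermite--Einstein $PU(\rho)$-connection, see \cite{AB}. Verbitsky's theorem (\cite[Thm.\ 2.5 and Sect.\ 11]{Ver2}, used on products in \cite[Sect.\ 5]{Mar2}) says that such a connection is hyperholomorphic if $c_2(\cEnd\,\mc P)$ is $SU(2)$-invariant. This means that its curvature is $SU(2)$-invariant. So it is integrable and Hermite--Einstein for each of the complex structures, and the same is true for its restriction to any slice $X\times\{z\}$. This defines $\mc P_\Pi$ and shows that $\mc P_\Pi$ and all its slices are polystable.

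The dimensions of the cohomology groups of a hyperholomorphic vector bundle do not depend on the complex structure (\cite[Sect.\ 8]{Ver2}). We apply this to $\cEnd\,\mc P$ and to $\cEnd\,\mc P_z$. It shows that $\mc P_\Pi$ and its slices are simple, hence stable, and that the dimensions in c) are preserved. By uniqueness of the Hermite--Einstein connection, a holomorphic isomorphism between two slices of $\mc P_\Pi$ preserves the connections. It is therefore holomorphic for the original complex structure as well. So c) holds for $\mc P_\Pi$. Condition a) is topological.\pfend

The moduli space of $\omega$-stable $\PP^{\rho-1}$-bundles on $X$ is a Hausdorff complex space, which is locally the quotient of a Kuranishi space by the automorphism group of the bundle. We do not pass to its reduction.

\begin{lem}\label{component}
If $(X,X',\omega,\mc P)$ is admissible, then $z\mapsto\mc P_z$ is an isomorphism of $X'$ onto a connected component of this moduli space.
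\end{lem}
\pf Let $\mc E$ be a twisted vector bundle with $\PP(\mc E)=\mc P_z$. An automorphism of $\mc P_z$ comes from an isomorphism $\mc E\cong\mc E\otimes\mc L$. The line bundle $\mc L$ is torsion, hence trivial, and $\mc E$ is simple. So $\mc P_z$ has no non-trivial automorphisms. Near $\mc P_z$ the moduli space is thus a closed subspace of a ball in $H^1(\cEnd\,\mc P_z)\cong\CC^{2m}$. The classifying map is injective and $X'$ is smooth of dimension $2m$, so its composition with the inclusion into the ball is an open embedding. It follows that the moduli space is smooth at $\mc P_z$ and that the classifying map is an open embedding. Its image is closed because $X'$ is compact.\pfend

We call a K\"ahler class on a hyperk\"ahler manifold $X$ \emph{generic} if it is not orthogonal to any non-zero element of $\NS(X)$. If the Picard number is at most one, every K\"ahler class is generic.

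\begin{prop}\label{reach}
Every $X\in\mathfrak M$ with a generic K\"ahler class $\omega$ is part of an admissible quadruple $(X,X',\omega,\mc P)$. Every $X'\in\mathfrak M'$ with a generic K\"ahler class $\omega'$ is part of an admissible quadruple $(X,X',\psi\omega',\mc P)$.
\end{prop}
\pf Call a period $\Pi$ \emph{general} if $\Pi^\perp\cap\Lambda=0$, and \emph{attained} if it is the period of an admissible quadruple. The twistor line of a generic K\"ahler class contains general periods. The class $\omega_\varepsilon$ on $Y$ is generic for irrational $\varepsilon$. So some general period is attained, by Lemma \ref{step}.

Let $(X,X',\omega,\mc P)$ be admissible with general period $\Pi$. Then $\Pic(X\times X')=0$. The K\"ahler cones of $X$ and $X'$ are their positive cones (\cite{Huy1}). Stability of $\mc P$ just means that the twisted bundle has no subsheaf of smaller positive rank, so it does not depend on the K\"ahler class. We may therefore replace $\omega$ by any class in the positive cone. By Lemma \ref{step}, every period which lies in a common positive three-space with $\Pi$ is attained.

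Every point of the period domain has a neighbourhood in which any two general periods are joined by three such steps. Indeed, write them as $\la x,y\ra$ and $\la x',y'\ra$ with nearby bases. Choose $z$, not orthogonal to any non-zero element of $\Lambda$, such that $\la x,y,z\ra$, $\la x,y',z\ra$ and $\la x',y',z\ra$ are positive three-spaces. Then pass through the general periods $\la x,z\ra$ and $\la y',z\ra$. The period domain is connected and general periods are dense, so all general periods are attained.

Now let $(X,\omega)$ be given and choose a twistor fibre $(X_\Pi,\omega_\Pi)$ with general period. By the global Torelli theorem (\cite{Ver4}, \cite{Huy2}), $X_\Pi$ is the only point of $\mathfrak M$ with this period. So it belongs to an admissible quadruple, and we may take $\omega_\Pi$ as the K\"ahler class. Lemma \ref{step} takes us back to $(X,\omega)$. The argument for $(X',\omega')$ is the same.\pfend

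\begin{thm}\label{main}
Let $m,n\geq2$ be integers such that $(m-1)(n-1)$ is a square, and let $\rho$ be given by (\ref{rank}).
\begin{enumerate}[a)]
\item Let $X$ be a hyperk\"ahler manifold of $K3^{[n]}$-type. There is a dense open subset of its K\"ahler cone, containing all generic classes, such that for every $\omega$ in this subset the moduli space of $\omega$-stable $\PP^{\rho-1}$-bundles on $X$ has a connected component $X'$ which is a hyperk\"ahler manifold of $K3^{[m]}$-type. There is a universal bundle $\mc P$ on $X\times X'$. It has a hyperholomorphic connection, and the mixed K\"unneth component of $c_2(\cEnd\,\mc P)$ is a non-zero multiple of a Hodge isometry $H^2(X',\QQ)\to H^2(X,\QQ)$.
\item Every hyperk\"ahler manifold of $K3^{[m]}$-type is isomorphic to such a component $X'$ for some $(X,\omega)$.
\item If the manifold given in a) or b) is projective, then both $X$ and $X'$ are projective, and $\omega$ can be chosen to be the class of an ample line bundle.
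\end{enumerate}
\end{thm}
\pf For fixed $X$, $X'$ and $\mc P$, admissibility is an open condition on $\omega$. Indeed $\mc P$ is simple, so by the implicit function theorem the Hermite--Einstein equation remains solvable after a small change of the K\"ahler metric (cf.\ \cite[Ch.\ 5]{LT}). Generic classes are dense in the K\"ahler cone. Parts a) and b) now follow from Proposition \ref{reach}, Lemma \ref{component} and the proof of Lemma \ref{step}.

A hyperk\"ahler manifold is projective if and only if it has a rational $(1,1)$-class of positive square (\cite{Huy1}), and this property is preserved by $\psi$. In the projective case we start from a generic class in the real ample cone. Then $\omega$ lies in $\NS(X)_\RR$, and by openness we may move it to a rational class and rescale.\pfend

\noindent\emph{Remark:} For $n=2$ we have $a=b=1$, $k=l$ and $\rho=8k^3$. For $F\in M^\circ$ the bundle $\mc U_F=\Psi(A\boxtimes F^\vee\oplus F^\vee\boxtimes A)$ is then one of the bundles of \cite{OG2}. The cases suggested in \cite{OG3} are those where $a$ divides $k$. The first case beyond them is $(n,m)=(5,2)$, where $a=b=2$, $k=l=1$ and $f=2$. So every fourfold of $K3^{[2]}$-type is a connected component of a moduli space of stable twisted bundles of rank $320$ on a tenfold of $K3^{[5]}$-type.

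\section{The case of projective manifolds}\label{projective}
On suitable locally complete families of polarised manifolds the twist disappears, and we obtain components of the usual moduli spaces of sheaves.

\begin{cor}
Let $(m-1)(n-1)$ be a square. Let $D$ be any ample class on $Y$ which is congruent to $c_1(\mc U_F)$ modulo $\rho$, and let $(X,D)$ be a polarised deformation of $(Y,D)$ of Picard number one. Then the moduli space of Gieseker semistable sheaves on $X$ has a connected component which is a hyperk\"ahler manifold of $K3^{[m]}$-type and consists of slope stable vector bundles of rank $\rho$ with first Chern class $D$.
\end{cor}
\pf Mark $X$ by parallel transport. Proposition \ref{reach} gives an admissible quadruple $(X,X',D,\mc P)$, which is obtained from $\PP(\mc U)$ by twistor deformations and isomorphisms of marked manifolds. These operations preserve the topological class of $\mc P_z$ in $H^2(X,\ZZ/\rho)$. So this class is the reduction of the algebraic class $D$, and its image in the Brauer group vanishes. Locally over $X'$, the bundle $\mc P$ is thus the projectivisation of a family of vector bundles with first Chern class $D$. Now the proof of Lemma \ref{component} applies to the moduli space of sheaves.\pfend

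The next statement is due to Markman \cite{Mar2} for $m=n$, and to O'Grady \cite{OG3} if $m-1$ and $n-1$ are both squares. We deduce it from Theorem \ref{main} in the same way as O'Grady deduces his case.

\begin{cor}
Let $m,n\geq2$ be arbitrary and let $X$ and $X''$ be projective hyperk\"ahler manifolds of $K3^{[n]}$-type and $K3^{[m]}$-type. Then every Hodge isometry $\varphi\colon H^2(X'',\QQ)\to H^2(X,\QQ)$ is induced by an algebraic cycle.
\end{cor}
\pf The two lattices have discriminants $2(m-1)$ and $2(n-1)$, so $(m-1)(n-1)$ is a square. Theorem \ref{main} gives a projective manifold $X'$ and a bundle $\mc P$ on $X\times X'$. The classes $\Delta_X$ and $\Delta_{X'}$ are restrictions of $c_2(\cEnd\,\mc P)$ to slices, so the tensor $\psi\in H^2(X)\otimes H^2(X')$ is algebraic. The bilinear form $(\alpha,\alpha')\mapsto\int_{X'}\alpha\alpha'\sqrt{\td_{X'}}$ on $H^2(X')$ is a non-zero multiple of $q$, see \cite{Nie}. Multiplying the tensor by the component of $\sqrt{\td_{X'}}$ in $H^{4m-4}(X')$, we thus obtain an algebraic correspondence which induces a non-zero multiple of the map $\psi$. Finally $\psi^{-1}\varphi$ is a Hodge isometry between two projective manifolds of $K3^{[m]}$-type. It is algebraic by \cite[Thm.\ 1.1]{Mar2}.\pfend

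\end{document}
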